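\documentclass[10pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{para}[thm]{}
\numberwithin{equation}{thm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathbf G}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathscr F\!\ell}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\wt}{\widetilde}

\title{Perfectoidness of Minimal Compactifications of Shimura Varieties}
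\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Shimura datum and every prime $p$, we prove that the minimal compactification at infinite level at $p$ is a perfectoid space. In fact, the inverse image of any affinoid open subset at finite level is affinoid perfectoid. Moreover, the Hodge--Tate period map extends to the minimal compactification, and the inverse image of any rational open subset of the flag variety is affinoid perfectoid. Outside the pre-abelian case, the minimal compactification was known to be perfectoid only for large $p$. We use no integral models: the proof combines geometric Sen theory, ramification bounds which are uniform in the level, and a glueing argument along hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}\label{para:intro}
Much of what is known about the $p$-adic cohomology of Shimura varieties rests on Scholze's discovery that their minimal compactifications become perfectoid at infinite level \cite{Sch15}. Let $(\G,\mathbf X)$ be a Shimura datum. We fix a prime $p$, an isomorphism between $\mathbb C$ and $C=\mathbb C_p$, and a compact open subgroup $K^p\subseteq\G(\mathbb A_f^p)$. For a compact open subgroup $K_p\subseteq \G(\Q_p)$, let $\Sh^*_{K^pK_p}$ be the adic space over $C$ attached to the minimal (Baily--Borel) compactification of the Shimura variety of level $K^pK_p$. We form the diamond
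\[
\Sh^*_{K^p}=\lim_{K_p}\Sh^{*}_{K^pK_p}.
\]
Our purpose is to remove the assumptions from the following theorem.
\end{para}

\begin{thm}[{Hansen--Johansson \cite[1.5]{HJ23}, Nath \cite[Theorem A]{Nat26}}]\label{thm:known}
Assume that $(\G,\mathbf X)$ is of pre-abelian type, or that $p$ is sufficiently large with respect to $(\G,\mathbf X)$. Then $\Sh^*_{K^p}$ is a perfectoid space.
\end{thm}

\begin{para}
Hansen and Johansson, who expected the statement to hold in general, reduce it to Scholze's theorem for the Siegel datum; open Shimura varieties of abelian type had been treated by Shen \cite{She17}. Nath develops canonical subgroups on integral canonical models; see also Partofard \cite{Par26} for proper Shimura varieties. The restriction on $p$ in \cite{Nat26} comes both from the integral models and from the analysis of the boundary \cite[1.1.1]{Nat26}. Applications also require the Hodge--Tate period map $\pi_{\HT}:\Sh^*_{K^p}\to\Fl$ to be affine. For data of Hodge type and of abelian type, suitable affinoids of the flag variety $\Fl$ are constructed in \cite{Sch15} and \cite[4.4, 4.5]{BP21}.

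Another approach comes from the geometric Sen theory of Pan \cite{Pan22} and Rodr\'iguez Camargo \cite{RC26}. The latter conjectured that a $p$-adic Lie torsor is perfectoid if and only if its Sen map is injective at every point, and he verified this injectivity for all Shimura varieties \cite{RC22}. He \cite{He26} proved that injectivity implies the perfectoidness of the completed stalks. Bellovin--Cai--Howe \cite{BCH25} proved the conjecture over abelian varieties, while Qiu--Yu \cite{QY26} disproved the ``only if'' part in general. These works concern torsors over smooth or log smooth spaces. The minimal compactifications, however, are singular, and their tower is ramified along the boundary.
\end{para}

\begin{para}\label{para:rational}
Let $\mathcal L$ be the anticanonical bundle of $\Fl$, which is very ample. We call an open subset of $\Fl$ \emph{rational} if it has the form $\{|f_1|,\dots,|f_s|\leq|f_0|\}$, where $f_0,\dots,f_s$ are global sections of a positive power of $\mathcal L$ without common zero. These subsets are affinoid and form a basis of the topology. Our main result is the following.
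\end{para}

\begin{thm}[see Section \ref{sec:proof}]\label{thm:main}
Let $(\G,\mathbf X)$ be any Shimura datum and let $p$ be any prime.
\begin{enumerate}
\item For any $K_p$ and any affinoid open subset $V\subseteq\Sh^*_{K^pK_p}$, the inverse image of $V$ in $\Sh^*_{K^p}$ is affinoid perfectoid. In particular, $\Sh^*_{K^p}$ is a perfectoid space with Zariski closed boundary.
\item The Hodge--Tate period map of the open Shimura variety extends uniquely to a morphism $\pi_{\HT}:\Sh^*_{K^p}\to\Fl$, which is $\G(\Q_p)$-equivariant. For any rational open subset $U\subseteq\Fl$, the space $\pi_{\HT}^{-1}(U)$ is affinoid perfectoid, and it is the inverse image of an affinoid open subset of $\Sh^*_{K^pK_p}$ for all small enough $K_p$.
\end{enumerate}
\end{thm}

Earlier proofs exhibit particular affinoids with perfectoid inverse image. To our knowledge, the assertion for \emph{all} affinoids in (1) is new even for modular curves. We deduce it from a general criterion for towers over singular affinoids (\ref{thm:strata}). The proof has four steps.
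\begin{enumerate}
\item Consider a $p$-adic Lie torsor over a smooth affinoid whose Sen map becomes invertible after a $\Q_p$-linear projection. We construct a Kummer tower whose Sen map is close to that of the torsor. At each level, the two towers then differ by covers whose ramification is bounded by one small constant. This yields elements of trace $1$ with denominators bounded independently of the level. Extracting $p$-th roots repeatedly makes these denominators arbitrarily small, and perfectoidness follows (Sections \ref{sec:trace} and \ref{sec:sen}).
\item Let $J$ be a function on a tower of affinoids. If the locus $J=0$ and all the loci $|J|\geq|p^r|$ are affinoid perfectoid, then so is the tower. Here the roots $|J|^{1/p^n}$ serve as weights (Section \ref{sec:glue}). This removes the projection from step (1), and it allows induction over a stratification.
\item The strata of the minimal compactification are quotients of smaller Hermitian symmetric domains, so that Rodr\'iguez Camargo's computation applies to each of them (Section \ref{sec:proof}).
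\item Taking norms on the affine cone, we approximate powers of the coordinates of $\pi_{\HT}$ by automorphic forms of finite level. This gives the affineness (Section \ref{sec:tower}).
\end{enumerate}

\section{Notation and Conventions}

\begin{para}
Let $v$ be the valuation of $C$ with $v(p)=1$. We fix compatible elements $p^a\in C$ for $a\in\Q$, and a compatible system $(\zeta_{p^n})$ of primitive roots of unity, which trivializes all Tate twists. Almost mathematics refers to the maximal ideal of $\OO_C$. Rigid spaces over $C$ are identified with their diamonds. On a diamond, $\OO$ and $\OO^+$ denote the completed structure sheaves, and cohomology is v-cohomology \cite{Sch17}.

For a function $f$ on a quasi-compact diamond, $v(f)$ is the infimum of its valuations at the points of rank one. On a reduced affinoid algebra $T$ this is the spectral valuation, and we put $T^+=\{v\geq0\}$. We use the same notation for filtered unions of such algebras, and completions are taken with respect to $v$. We write $f\equiv g \bmod p^a$ if $v(f-g)\geq a$.
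\end{para}

\begin{para}\label{para:facts}
We call a spatial diamond $D$ over $C$ \emph{acyclic} if $H^i(D,\OO^+/p)$ is almost zero for all $i>0$. We use the following standard facts.
\begin{enumerate}
\item An affinoid perfectoid $D$ is acyclic, and $H^0(D,\OO^+/p)$ is almost isomorphic to $\OO^+(D)/p$ \cite[8.8]{Sch17}. Rational subsets of $D$ and zero loci of functions on $D$ are affinoid perfectoid.
\item The cohomology of $\OO^+/p$ turns cofiltered limits of spatial diamonds into colimits, since this sheaf comes from the \'etale site (\cite[\S2]{MW23}, \cite[\S14]{Sch17}).
\item Let $T$ be a filtered union of reduced affinoid algebras along finite injective maps. If, for some $0<a\leq1$, every element of $T^+$ is a $p$-th power in $T^+$ modulo $p^a$, then the completion of $T$ is perfectoid. If the completion is perfectoid, then this property holds with $a=1$.
\item Let $q:D'\to D$ be a quasi-compact surjective morphism of locally spatial diamonds. A function on $D'$ which is constant on the fibre over each geometric point of rank one descends to $D$. Indeed, $q$ is a v-cover \cite[12.11]{Sch17}, and a function on $D'\times_DD'$ which vanishes at all points of rank one is zero.
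\end{enumerate}
\end{para}

\begin{para}
A \emph{tower} is a sequence $V_0\leftarrow V_1\leftarrow\cdots$ of reduced rigid spaces with finite surjective transition maps. We denote both the tower and its limit in diamonds by $\wt V$. A tower of affinoids is \emph{strongly perfectoid} if the completion of $\colim\OO(V_n)$ is perfectoid. In this case the completion represents $\wt V$, so that $\wt V$ is affinoid perfectoid. By a \emph{cover} we mean a finite \'etale morphism of constant positive degree.
\end{para}

\section{Approximation at Finite Level}\label{sec:tower}

A function on the limit of a tower need not be a limit of functions of finite level. We show that it becomes one on suitable covers, and we return to the tower by taking norms.

\begin{lem}\label{lem:approx}
Let $\wt V$ be a tower of affinoids, let $f_1,\dots,f_s\in\OO(\wt V)$, and let $N\in\mathbb N$. There exist $n$, a cover $V'\to V_n$ and $f_i'\in\OO(V')$ such that $f'_i\equiv f_i\bmod p^N$ on $\wt V\times_{V_n}V'$.

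In particular, if $m$ is the degree of the cover, then the value of the norm $F_i\in\OO(V_n)$ of $f_i'$ at any geometric point of $\wt V$ of rank one is a product of $m$ numbers congruent to the value of $f_i$ modulo $p^N$.
\end{lem}
\begin{proof}
We follow the construction in \cite[15.3]{Sch17}. Put $T=\colim\OO(V_n)$. For $f\in T^+$, the algebra $T[z]/(z^{p^2}-pz-f)$ is finite \'etale over $T$, because $z$ is integral and $p(1-pz^{p^2-1})$ is a unit. In this algebra $f\equiv(z^p)^p\bmod p$. We adjoin such roots for all $f$, and we repeat this countably many times. The result is a filtered union $T_\infty$ of finite \'etale $T$-algebras, each coming from a cover of some $V_n$.

The completion of $T_\infty$ is perfectoid by \ref{para:facts}(3). It represents the limit of the corresponding covers of $\wt V$, and this limit surjects onto each of them. The pullback of $f_i$ lies in the completion of $T_\infty$, so it can be approximated by an element of $T_\infty$.
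\end{proof}

\begin{cor}\label{cor:laurent}
Let $\wt V$ be a tower of affinoids, $J\in\OO(\wt V)$ and $r\in\Z$. Then $\{|J|\geq|p^r|\}$ is the inverse image of an affinoid open subset of some $V_n$.
\end{cor}
\begin{proof}
Apply \ref{lem:approx} to $J$ with $N>r$. The given subset is defined by $|F|\geq|p^{mr}|$.
\end{proof}

\begin{lem}[{cf. \cite[3.3.25]{KL16}}]\label{lem:finite}
Let $\wt V$ be a tower of affinoids and let $V'\to V_n$ be a cover. If the tower $(V_k\times_{V_n}V')_{k\geq n}$ is strongly perfectoid, then so is $\wt V$.
\end{lem}
\begin{proof}
Let $T\subseteq T'$ be the unions of the coordinate rings of the two towers. Let $m$ be the degree and $a=v(m)$. Given $f\in T^+$, choose $g\in T'^+$ with $g^{p^{a+1}}\equiv f\bmod p$. The $m$ values of $g$ above any geometric point are congruent modulo $p^{1/p^{a+1}}$. Hence their $p^a$-th elementary symmetric function $e\in T^+$ satisfies
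\[
e\equiv cg^{p^a}\bmod p^{1/p^{a+1}},\qquad c=\tbinom{m}{p^a}\in\Z_p^\times.
\]
Thus $(e/c)^p\equiv f\bmod p^{1/p^a}$, and we apply \ref{para:facts}(3).
\end{proof}

The sections $\sigma_j$ in the next proof play the role of Scholze's fake Hasse invariants \cite{Sch15}.

\begin{prop}\label{prop:hasse}
Let $\wt X$ be a tower of projective varieties, and let $\omega$ be an ample line bundle on $X_0$. Let $f_0,\dots,f_s$ be sections of the pullback of $\omega$ to $\wt X$ without common zero. Then $\{|f_1|,\dots,|f_s|\leq|f_0|\}$ is the inverse image of an affinoid open subset of some $X_n$.
\end{prop}
\begin{proof}
Let $L_n$ be the total space of $\omega^{-1}$ over $X_n$, and let $Z_n$ be the analytification of the cone $\operatorname{Spec}\bigoplus_{k\geq0}H^0(X_n,\omega^k)$. The $Z_n$ form a tower. The map $L_n\to Z_n$ is proper and surjective, and it is an isomorphism away from the zero section. We regard $f_j$ as a function on $\wt L$. It vanishes on the zero section, so it descends to $\wt Z$ by \ref{para:facts}(4).

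The disc bundle $\mathbb D=\{|f_0|,\dots,|f_s|\leq1\}\subseteq\wt L$ is quasi-compact, so it maps into an affinoid open subset $V_0\subseteq Z_0$. We apply \ref{lem:approx} with $N=1$ to the tower $(V_n)$ of inverse images of $V_0$. This gives $n$, $m$ and $F_j\in\OO(V_n)$ with $F_j\equiv f_j^m\bmod p$ on $\mathbb D$. Let $\sigma_j\in H^0(X_n,\omega^m)$ be the term of degree $m$ in the Taylor expansion of $F_j$ along the zero section of $L_n$.

The fibre of $\mathbb D$ over a geometric point of $\wt X$ of rank one is a disc $\{\lambda e: |\lambda|\leq1\}$, where $\max_j|f_j(e)|=1$. On this disc $f_j^m=f_j(e)^m\lambda^m$. Cauchy's inequality for the coefficient of $\lambda^m$ in $F_j-f_j^m$ gives
\[
|\sigma_j(e)-f_j(e)^m|\leq|p|.
\]
Consequently the $\sigma_j$ have no common zero, and at any point of $\wt X$ the absolute value $|f_0|$ is maximal among the $|f_j|$ if and only if $|\sigma_0|$ is maximal among the $|\sigma_j|$. As $\omega$ is ample, $(\sigma_0:\cdots:\sigma_s):X_n\to\mathbb P^s$ is finite. Hence $\{|\sigma_1|,\dots,|\sigma_s|\leq|\sigma_0|\}$ is affinoid.
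\end{proof}

\section{Glueing along Hypersurfaces}\label{sec:glue}

\begin{lem}\label{lem:criterion}
An acyclic tower of affinoids $\wt V$ is affinoid perfectoid.
\end{lem}
\begin{proof}
Put $R^+=\OO^+(\wt V)$ and $R=R^+[1/p]=\OO(\wt V)$. By d\'evissage and passage to the limit, $H^1(\wt V,\OO^+)$ is almost zero. Hence $R^+/p^a\to H^0(\wt V,\OO^+/p^a)$ is an almost isomorphism for every $a>0$. The Frobenius $\OO^+/p^{1/p}\to\OO^+/p$ is an isomorphism of sheaves, so $R$ is perfectoid \cite[5.2]{Sch12}.

Put $Y=\Spa(R,R^+)$. There is a tautological morphism $\alpha:\wt V\to Y$. The maps $\OO(V_n)\to R$ define $\beta:Y\to\wt V$ with $\beta\alpha=\mathrm{id}$. On global functions, $\alpha^*$ is bijective and $\alpha^*\beta^*=\mathrm{id}$. Therefore $\beta^*\alpha^*=\mathrm{id}$, and $\alpha\beta=\mathrm{id}$ because $Y$ is affinoid.
\end{proof}

\begin{prop}\label{prop:glue}
Let $D$ be a spatial diamond over $C$ and let $J_1,\dots,J_s\in\OO(D)$. Assume that
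\begin{enumerate}
\item $\{|J_a|\geq|p^r|\}$ is affinoid perfectoid for all $1\leq a\leq s$ and $r\in\Z$, and that
\item the common zero locus of $J_1,\dots,J_s$ is acyclic.
\end{enumerate}
Then $D$ is acyclic.
\end{prop}
\begin{proof}
By \ref{para:facts}(1), the assumptions hold for the zero locus of $J_1$ with the functions $J_2,\dots,J_s$. By induction we may thus assume that $s=1$. We write $J=J_1$, and we rescale it so that $|J|\leq1$. For $r\geq1$ put
\[
E_r=\{|J|\geq|p^r|\},\qquad N_r=\{|J|\leq|p^r|\},\qquad S_r=E_r\cap N_r.
\]
All cohomology below has coefficients in $\OO^+/p$, and we work up to almost isomorphism. Let $K_r$ be the fibre of $\mathrm R\Gamma(D)\to\mathrm R\Gamma(N_r)$. The limit of the $N_r$ is the zero locus of $J$. By \ref{para:facts}(2), it therefore suffices to show that $\colim_rH^i(K_r)=0$ for $i>0$.

For $r'\geq r$, the opens $E_{r'}$ and $N_r$ cover $D$. So $K_r$ is also the fibre of $\mathrm R\Gamma(E_{r'})\to\mathrm R\Gamma(E_{r'}\cap N_r)$, and these two spaces are affinoid perfectoid. Thus $H^i(K_r)=0$ for $i\geq2$, and $H^1(K_r)$ is
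\[
Q_r=\operatorname{Coker}\bigl(\OO^+(E_r)/p\to\OO^+(S_r)/p\bigr).
\]
The transition map $Q_r\to Q_{r'}$ is the composite of restriction maps
\[
Q_r\xleftarrow{\ \sim\ }\operatorname{Coker}\bigl(\OO^+(E_{r'})/p\to\OO^+(E_{r'}\cap N_r)/p\bigr)\longrightarrow Q_{r'}.
\]
In particular, it is $\OO^+(E_{r'})$-linear.

Take $r'=p^n>r$. Since $|J|$ is bounded below on $E_{r'}$, the approximation lemma \cite[6.7]{Sch12} gives a function $g$ on the tilt of $E_{r'}$ with $|g^\sharp|=|J|$. Put $\tau=(g^{1/p^n})^\sharp\in\OO^+(E_{r'})$. On $S_r$ we have $|\tau|=|p^{r/p^n}|$, whence $p^{r/p^n}Q_r\subseteq\tau Q_r$. On $S_{r'}$ we have $|\tau|=|p|$, whence $\tau Q_{r'}=0$. So the image of $Q_r$ in $Q_{r'}$ is killed by $p^{r/p^n}$. Letting $n\to\infty$, we see that $\colim_rQ_r$ is almost zero.
\end{proof}

\section{Ramification and Normalized Traces}\label{sec:trace}

Throughout this section, $d\geq1$ and $M\geq5$ are integers, and $\epsilon=p^{4-M}$. We denote by $E$ the completion of $C(g_1,\dots,g_d)$ for the Gauss norm. The estimates below continue those of Tate \cite{Tat67} and Faltings \cite{Fal88}; see \cite{He26} for general valuation fields. What matters for us is that the bound $\epsilon$ depends only on $M$.

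\begin{defn}\label{defn:unram}
Let $F$ be a finite \'etale $E$-algebra. A $\Z/p$-torsor $F'$ over $F$ is \emph{$\epsilon$-unramified} if there is $y\in F'$ with the following property. Above each $\overline E$-point of $F$, the $p$ values of $y$ are integral, and their pairwise differences have valuation $\epsilon/(p-1)$. This property is stable under base change.
\end{defn}

\begin{prop}\label{prop:field}
Let $F$ be a finite field extension of $E$, and let $\phi:\Gal(\overline F/F)\to\Z/p^M$ be a continuous homomorphism. Assume that there is an element $b$ of the completion $\Omega$ of $\overline F$ such that
\[
\sigma b-b\equiv\phi(\sigma)\bmod p^M\qquad\text{for all }\sigma\in\Gal(\overline F/F).
\]
Then the $\Z/p$-torsor defined by $\phi \bmod p$ is $\epsilon$-unramified.
\end{prop}
\begin{proof}
The field $E$ is stable \cite[5.3.2]{BGR84} and has divisible value group. Thus $F$ has value group $\Q$, and its residue field $k_F$ is a function field in $d$ variables over $\overline{\mathbb F}_p$. Write $F$ as the completion of a finite extension $L$ of $C(g_1,\dots,g_d)$. Choose units $T_1,\dots,T_d\in L$ lifting a separating transcendence basis of $k_F$. Let $E^{(j)}$ be the completion of $C(T_1^{p^j},\dots,T_d^{p^j})$. Then $F$ is finite over $E^{(0)}$, and it is unramified by stability. Let $F^{(j)}$ be the maximal unramified extension of $E^{(j)}$ in $F$. Its residue field is $k_F^{p^j}$. We have the following properties.
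\begin{enumerate}
\item[(a)] The monomials $T^\alpha$ with $0\leq\alpha_i<p^j$ form an orthonormal basis of $F$ over $F^{(j)}$. Likewise, those with $\alpha_i\in\Z[1/p]\cap[0,1)$ form an orthonormal basis of $F_\infty=F(T_1^{1/p^\infty},\dots,T_d^{1/p^\infty})$ over $F$.
\item[(b)] The derivation $D_i=T_i\partial/\partial T_i$ maps $\OO_{F^{(j)}}$ into $p^j\OO_{F^{(j)}}$.
\item[(c)] Every element of $\OO_{F^{(j+1)}}$ is congruent modulo $p$ to the $p$-th power of an element of $\OO_{F^{(j)}}$.
\end{enumerate}
Property (a) holds because the $T_i$ reduce to a $p$-basis of $k_F$. Properties (b) and (c) are clear for the fields $E^{(j)}$, and they pass to the unramified extensions by \'etaleness and Hensel's lemma.

By Kummer theory, $\phi$ is the character attached to a $p^M$-th root of a unit $u\in \OO_F$. By density we may take $u\in L$. Choose compatible systems $u^\flat$ and $T_i^\flat$ of $p$-power roots of $u$ and $T_i$. Let $\phi_u$ and $\phi_i$ be the corresponding $\Z_p$-valued characters, so that $\phi_u\equiv\phi\bmod p^M$. Put $a_i=D_iu/u$.

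\emph{Step 1: the cocycle $\phi_u-\sum a_i\phi_i$ is a coboundary in $\Omega$.} This is the usual compatibility of Kummer theory with the Hodge--Tate decomposition (cf. \cite{Hyo86}), and we recall the argument. Put $B_2(\Omega)=B^+_{\mathrm{dR}}(\Omega)/\mathrm{Fil}^2$. It is a square-zero extension of $\Omega$, with kernel generated by $\mu=[(\zeta_{p^n})_n]-1$. Choose an abstract ring section $C\to B_2(C)$. It extends uniquely to a lift $\iota:L\to B_2(\Omega)$ of the inclusion $L\subseteq\Omega$ such that $\iota(T_i)=[T_i^\flat]$. The difference $\sigma\iota-\iota$ is a $C$-derivation sending $T_i$ to $\mu\phi_i(\sigma)T_i$. Hence
\[
\sigma\iota(u)=\iota(u)\bigl(1+\mu\textstyle\sum a_i\phi_i(\sigma)\bigr),\qquad\sigma[u^\flat]=[u^\flat]\bigl(1+\mu\phi_u(\sigma)\bigr).
\]
Writing $[u^\flat]/\iota(u)=1+\mu b'$ with $b'\in\Omega$, we get $\sigma b'-b'=\phi_u(\sigma)-\sum a_i\phi_i(\sigma)$.

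\emph{Step 2: $v(D_iu)\geq M-2$ for all $i$.} The element $b-b'$ has coboundary $\sum a_i\phi_i$ modulo $p^M$. In particular, it is invariant modulo $p^M$ under $\Gal(\overline F/F_\infty)$. By Ax's lemma \cite{Ax70}, whose constant is $p/(p-1)^2\leq2$, it is congruent modulo $p^{M-2}$ to some $x\in F_\infty$. Let $\gamma_1,\dots,\gamma_d$ be the basis of $\Gal(F_\infty/F)$ dual to the $\phi_i$. Then $\gamma_ix-x\equiv a_i\bmod p^{M-2}$. The coefficient of $1$ in the expansion (a) of $\gamma_ix-x$ is zero. Hence $v(a_i)\geq M-2$.

\emph{Step 3.} Put $j=M-4$, and write $u=\sum u_\alpha T^\alpha$ with $u_\alpha\in\OO_{F^{(j)}}$. The coefficient of $T^\alpha$ in $D_iu$ is $\alpha_iu_\alpha+D_iu_\alpha$. If $\alpha_i\neq0$, then by (b) it has valuation $v(\alpha_iu_\alpha)\leq j-1+v(u_\alpha)$. By Step 2, $v(u_\alpha)\geq3$ for all $\alpha\ne0$. Therefore $u/u_0$ is a $p$-th power in $F$.

By (c), $u_0$ is equivalent modulo $p$-th powers to an element $1+x$ with $x\in F^{(j-1)}$ and $v(x)\geq1$. Suppose in general that $x\in F^{(i+1)}$ and $v(x)\geq a$, where $a\in\Q_{>0}$. By (c) there is $z\in F^{(i)}$ with $v(z)\geq a/p$ and $v(x-z^p)\geq1+a$. Then
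\[
(1+x)/(1+z)^p\equiv1\bmod p^{1+a/p}.
\]
Repeating this, we find that $u$ is equivalent modulo $p$-th powers in $F$ to an element $1+x$ with
\[
v(x)\geq1+p^{-1}+\dots+p^{-(j-1)}=\tfrac{p}{p-1}(1-\epsilon).
\]
Our torsor is $F[s]/(s^p-1-x)$. Every value of $s-1$ has valuation at least $c=(1-\epsilon)/(p-1)$. The differences of the values of $s$ have valuation $1/(p-1)$. So $y=(s-1)/p^c$ has the required property.
\end{proof}

\begin{para}\label{para:chart}
Let $X=\Spa(A)$ be an affinoid with a finite \'etale surjection $g=(g_1,\dots,g_d):X\to\mathbb B^d$ onto the closed unit polydisc. Put $t_i=1+p^Mg_i$. We call $t=(t_1,\dots,t_d)$ a \emph{chart}. It is the composite of a finite \'etale map and a rational embedding into the torus $\{|t_i|=1\}$. Put $A_m=A[t_1^{1/p^m},\dots,t_d^{1/p^m}]$. The group of this Kummer tower is $\Gamma=\Z_p^d$, and we put $\Gamma_m=p^m\Gamma$.

Let $S$ be a finite \'etale $A_m$-algebra. For $m'\geq m$ put $S_{m'}=S\otimes_{A_m}A_{m'}$, and put $S_\infty=\colim S_{m'}$. The completion of $S_\infty$ is perfectoid \cite[4.5]{Sch13a}. We have
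\[
S_\infty=\bigoplus_\alpha S\,t^\alpha,\qquad \alpha\in(\Z[1/p]\cap[0,p^{-m}))^d.
\]
The \emph{normalized trace} $R_m:S_\infty\to S$ is the projection onto the summand with $\alpha=0$. Let $\kappa_m(S)$ be the least $\kappa\in[0,\infty]$ such that $v(R_mf)\geq v(f)-\kappa$ for all $f\in S_\infty$. Since $|t^\alpha|=1$, the same bound then holds for every coefficient of $f$. We call a $\Z/p$-torsor over $S$ \emph{$\epsilon$-unramified} if it becomes so after applying $-\otimes_{C\langle g\rangle}E$.
\end{para}

\begin{lem}\label{lem:kappa}
With the notation of \ref{para:chart}, put $\kappa=\kappa_m(S)$.
\begin{enumerate}
\item We have $\kappa_{m'}(S_{m'})\to0$ as $m'\to\infty$.
\item Assume that $\kappa\leq1/(p+1)$. Then $\kappa_{m+1}(S_{m+1})\leq\kappa/p$. Moreover, every element of $S^+$ is congruent modulo $p^{1-(p+1)\kappa}$ to the $p$-th power of an element of $S_{m+1}^+$.
\item If $S'$ is an $\epsilon$-unramified $\Z/p$-torsor over $S$, then $\kappa_m(S')\leq\kappa+\epsilon$.
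\end{enumerate}
\end{lem}
\begin{proof}
(1) By \cite[4.5(iii)]{Sch13a}, for any $\delta>0$ and large $m'$, the module $p^\delta S_\infty^+$ lies in the completion of $\bigoplus_\alpha S_{m'}^+t^\alpha$, where $\alpha\in(\Z[1/p]\cap[0,p^{-m'}))^d$.

(2) Let $f=\sum f_\alpha t^\alpha\in S_\infty^+$. As $v(f_\alpha)\geq-\kappa$, we have $f^p\equiv\sum f_\alpha^pt^{p\alpha}\bmod p^{1-p\kappa}$. The map $R_m$ keeps exactly the terms with $p\alpha\in p^{-m}\Z^d$. These are the indices kept by $R_{m+1}$ in $f$. Hence
\begin{equation}\label{eq:frob}
(R_{m+1}f)^p\equiv R_m(f^p)\bmod p^{1-(p+1)\kappa}.
\end{equation}
This gives $v(R_{m+1}f)\geq-\kappa/p$, which is the first assertion. Given $h\in S^+$, choose $f\in S_\infty^+$ with $f^p\equiv h\bmod p$. Then $R_m(f^p)\equiv h\bmod p^{1-\kappa}$. By \eqref{eq:frob}, $R_{m+1}f$ is integral and is the required root.

(3) Write $T_E=T\otimes_{C\langle g\rangle}E$ for a finite \'etale $C\langle g\rangle$-algebra $T$. Spectral valuations are computed by characteristic polynomials over $C\langle g\rangle$, so $T\to T_E$ is isometric. The fractions $f/a$ with $f\in T$ and $0\ne a\in C\langle g\rangle$ are dense in $T_E$, and $v(f/a)=v(f)-v(a)$. Thus the bound on $R_m$ holds for $(S_{m'})_E$, and it suffices to prove the bound for $(S'_{m'})_E$.

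Let $y\in S'_E$ be as in \ref{defn:unram}. Any $f\in(S'_{m'})_E$ can be written as $\sum_{i<p}f_iy^i$ with $f_i\in(S_{m'})_E$. Lagrange interpolation at each geometric point gives $v(f_i)\geq v(f)-\epsilon$. Hence $R_mf=\sum R_m(f_i)y^i$ has valuation at least $v(f)-\epsilon-\kappa$.
\end{proof}

\section{Towers with Injective Sen Maps}\label{sec:sen}

\begin{para}\label{para:sen}
Let $X$ be a smooth rigid space, and let $G$ be a compact $p$-adic Lie group with Lie algebra $\g$. Let $\wt X\to X$ be a pro-\'etale $G$-torsor. We regard it as the tower of its quotients by a cofinal sequence of open normal subgroups. Its \emph{geometric Sen map} is a morphism of vector bundles on $\wt X$,
\[
\theta:T_X\otimes\OO\longrightarrow\g\otimes\OO .
\]
It is compatible with pullback along morphisms of smooth rigid spaces, and with push-out along homomorphisms of $p$-adic Lie groups \cite[3.3.4]{RC26}. We call the torsor \emph{non-degenerate} if $\theta$ is injective at every point.

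We recall the local description of $\theta$ \cite[\S\S2.4, 3.2]{RC26}. Suppose that $X=\Spa(A)$ has a chart $t$. Let $B$ be the ring of functions on the affinoid perfectoid $\wt X\times_X\lim_m\Spa(A_m)$, with its action of $G\times\Gamma$. Put $\theta_i=\theta(t_i\partial/\partial t_i)\in\g\otimes B$. Let $V$ be a finite-dimensional $\Q_p$-representation of $G$, and let $G'\subseteq G$ be a small enough open subgroup. Then the $\Gamma$-locally analytic vectors are dense in $(V\otimes B)^{G'}$. On these vectors, the $i$-th basis element of $\operatorname{Lie}\Gamma$ acts as the $B$-linear endomorphism $\theta_i$ of $V\otimes B$. We fix the sign of $\theta$ by this rule.
\end{para}

\begin{prop}\label{prop:key}
Assume that $X=\Spa(A)$ is a smooth affinoid of pure dimension $d$. Assume also that there is a $\Q_p$-linear map $\ell:\g\to\Q_p^d$ such that $\ell\circ\theta$ is an isomorphism. Then $\wt X$ is strongly perfectoid.
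\end{prop}
\begin{proof}
The case $d=0$ is clear, so let $d\geq1$. Put $h=\dim\g$. We fix $M\geq5$ so large that, with $\epsilon=p^{4-M}$,
\[
\eta:=4h\epsilon\leq\frac1{8p}.
\]
By \ref{lem:finite}, we may replace $\wt X\to X$ by $\wt X\times_{X_n}X'\to X'$ for any cover $X'\to X_n$. This is a torsor under an open subgroup of $G$, and it satisfies the same assumptions.

\begin{lem}\label{lem:chart}
After such replacements, $X$ has a chart $t$, and $\g$ has a basis with coordinate functions $\lambda_1,\dots,\lambda_h$, such that $\lambda_s(\theta_i)\equiv\delta_{is}\bmod p^M$ for all $1\leq i\leq d$ and $1\leq s\leq h$.
\end{lem}
\begin{proof}
The components $\omega_1,\dots,\omega_d$ of $\ell\circ\theta$ form a basis of $\Omega^1_X\otimes\OO$ on $\wt X$. Call a $1$-form \emph{small} if its coordinates in this basis are $\equiv0\bmod p^M$. Choose $x_j\in A^+$ whose differentials generate $\Omega_X^1$. By \ref{lem:approx}, we may assume that there are $a_{ij}\in A$ such that $\omega_i-\sum_ja_{ij}dx_j$ is small.

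For integers $n>c>0$, the equations $z_j^{p^n}+p^cz_j=x_j$ define a cover of $X$. On it the $z_j$ are integral, and
\[
p^cdz_j=(1+p^{n-c}z_j^{p^n-1})^{-1}dx_j.
\]
Put $f_i=p^c\sum_ja_{ij}z_j$. If $c$ and $n-c$ are large, then $df_i-\sum_ja_{ij}dx_j$ is small. Passing to this cover, we may assume that there are $f_i\in A$ such that $df_i-\omega_i$ is small.

We next use a device of Kedlaya and Achinger, see \cite[6.6.1]{Ach17}. Let $(y_1,\dots,y_d):X\to\mathbb B^d$ be a Noether normalization. Choose an integer $e$ with $v(p^ef_i)>0$ for all $i$, and put $g_i=y_i^{p^{n}}+p^ef_i$ for a large $n$. The map $g$ has the same reduction as the finite map $(y_i^{p^n})_i$, so it is finite \cite[6.3.5]{BGR84}. For large $n$ the form $p^{-e}dg_i-\omega_i$ is small, so $g$ is also \'etale.

For the resulting chart $t_i=1+p^Mg_i$, the form $p^{-M-e}\,d\log t_i-\omega_i$ is small. Hence the components $\lambda_1,\dots,\lambda_d$ of $p^{M+e}\ell$ satisfy the required congruences. We complete them to a basis of $\g^\vee$ by linear forms divisible by a high power of $p$.
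\end{proof}

Let $\Lambda\subseteq\g$ be the lattice spanned by this basis. For large $k$, the Campbell--Hausdorff formula shows that $G_k=\exp(p^k\Lambda)$ is an open subgroup of $G$. It also shows that $p^{-k}\log$ induces an isomorphism of groups $G_k/G_{k+M}\cong\Lambda/p^M\Lambda$. We put
\[
A_{k,m}=\OO(\wt X/G_k)\otimes_AA_m,
\]
so that $B$ is the completion of the union of the $A_{k,m}$. For $1\leq s\leq h$ we define a homomorphism
\[
\psi_{k,s}:G_k\times\Gamma_k\longrightarrow\Z/p^M,\qquad(\exp\xi,a)\longmapsto p^{-k}(\lambda_s(\xi)-a_s),
\]
where $a=(a_1,\dots,a_d)\in p^k\Z_p^d$, and $a_s=0$ for $s>d$.

\begin{lem}\label{lem:period}
There is $k_0$ such that, for all $k\geq k_0$ and all $s$, some $b\in B$ satisfies
\[
\sigma b-b\equiv\psi_{k,s}(\sigma)\bmod p^M\qquad\text{for all }\sigma\in G_k\times\Gamma_k.
\]
\end{lem}
\begin{proof}
By Ado's theorem, an open subgroup of $G$ has a representation $\rho$ on $\Z_p^n$ which is faithful on $\g$. We regard $\g$ as a subspace of $\mathrm M_n(\Q_p)$, and we extend $\lambda_s$ to a linear form on $\mathrm M_n(\Q_p)$.

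Fix a large integer $N$, and let $G'$ be a small open subgroup acting trivially on $(\Z/p^{N+1})^n$. The group $H^1(G',\Z_p^n\otimes B^+)$ is almost zero \cite[4.12]{Sch13a}. So each standard basis vector is congruent modulo $p^N$ to an element of $(\Q_p^n\otimes B)^{G'}$. By \ref{para:sen}, we may take this element to be $\Gamma$-locally analytic. These vectors are the columns of a matrix $Y\in\mathrm M_n(B)$ with $Y\equiv1\bmod p^N$.

An element $\exp\xi\in G'$, acting on the entries, sends $Y$ to $\rho(\exp\xi)^{-1}Y$. The derivative of $Y$ along the $i$-th basis element of $\operatorname{Lie}\Gamma$ is $\theta_iY$. Therefore there is a constant $c$ such that, for all large $k$ and all $\sigma=(\exp\xi,a)\in G_k\times\Gamma_k$,
\[
\sigma Y-Y\equiv\Bigl(\sum_ia_i\theta_i-\xi\Bigr)Y\bmod p^{2k-c}.
\]
The matrices $p^{-k}(\sum a_i\theta_i-\xi)$ are bounded independently of $N$, $k$ and $\sigma$. By \ref{lem:chart}, the element $b=-p^{-k}\lambda_s(Y)$ thus works if we take first $N$ and then $k$ large enough.
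\end{proof}

Let $\Tr_j$ denote the sum of the translates under $\Gamma_j/\Gamma_{j+1}$, defined on $\Gamma_{j+1}$-invariant elements.

\begin{lem}\label{lem:uniform}
There is $j_0$ such that the following assertions hold for all $j\geq j_0$.
\begin{enumerate}
\item Every element of $A_{j,j}^+$ is congruent modulo $p^{1/2}$ to the $p$-th power of an element of $A^+_{j,j+1}$.
\item There is $w_j\in A_{j+1,j+1}$ with $\Tr_j(w_j)=1$ and $v(w_j)\geq-2\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m\geq k\geq k_0$. The restriction of $\psi_{k,s}\bmod p$ to $G_k\times\Gamma_m$ defines a $\Z/p$-torsor over $A_{k,m}$. We claim that it is $\epsilon$-unramified. Let $F$ be a field factor of $A_{k,m}\otimes_{C\langle g\rangle}E$. The map $A_{k,m}\to F$ extends to a map from $B$ to the completion of $\overline F$ which does not decrease valuations. Through this map, $\Gal(\overline F/F)$ acts by elements of $G_k\times\Gamma_m$. The claim now follows from \ref{lem:period} and \ref{prop:field}.

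If $m>k$, the tensor product of these $h$ torsors is $A_{k+1,m}$. Put $\kappa(k,m)=\kappa_m(A_{k,m})$. By \ref{lem:kappa} we obtain
\[
\kappa(k+1,m)\leq\kappa(k,m)+h\epsilon\quad\text{if }m>k,\qquad\quad\kappa(k,m+1)\leq\eta/2\quad\text{if }\kappa(k,m)\leq\eta.
\]
Suppose that $m\geq k$ and $\kappa(k,m)\leq\eta$. Since $\eta=4h\epsilon$, it follows that $\kappa(k+1,m+1)\leq\eta$, and also that $\kappa(k+2,m+1)\leq\eta$ if $m>k$. By \ref{lem:kappa}(1), we have $\kappa(k_0,m)\leq\eta$ for some $m\geq k_0$. From there, steps of the second kind reach the diagonal $k=m$, and steps of the first kind move along it. So there is $j_0$ with $\kappa(j,j)\leq\eta$ for all $j\geq j_0$. Assertion (1) follows from \ref{lem:kappa}(2).

For (2), put $S=A_{j,j}$ and $\Delta=(\Z/p)^d$. Let $S'\subseteq A_{j+1,j+1}$ be the $\Delta$-torsor over $S$ defined by $\psi_{j,1},\dots,\psi_{j,d}$ modulo $p$. The induced map $\Gamma_j/\Gamma_{j+1}\to\Delta$ is an isomorphism. By \ref{lem:kappa}(3) we have $\kappa_j(S')\leq\eta+d\epsilon$.

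Let $\Delta$ act on $S'_\infty=S'\otimes_SS_\infty$ through the first factor. By almost purity \cite[7.9]{Sch12}, the completion of $S'_\infty$ contains an element $w$ of $\Delta$-trace $1$ with $v(w)\geq-\epsilon$. After approximating $w$ and dividing by the trace, we may assume that $w\in S'_\infty$. The map $R_j$ commutes with $\Delta$. So $w_j=R_j(w)\in S'$ has trace $1$, and
\[
v(w_j)\geq-\eta-(d+1)\epsilon\geq-2\eta. \qedhere
\]
\end{proof}

For an integer $r\geq1$ and $\delta\in\Q_{>0}$, consider the following assertion.
\begin{itemize}
\item[$P(r,\delta)$:] For every $j\geq j_0$ there is $w_j\in A_{j+r,j+1}$ with $\Tr_j(w_j)=1$ and $v(w_j)\geq-\delta$.
\end{itemize}

\begin{lem}\label{lem:root}
Assume $P(r,\delta)$. Let $k\geq j\geq j_0$ satisfy $(k+1-j)\delta\leq1/(4p)$. Then every $f\in A^+_{k,j}$ is congruent modulo $p^{1/4}$ to the $p$-th power of an element of $A^+_{k+r,j}$.
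\end{lem}
\begin{proof}
By \ref{lem:uniform}(1), there is $x\in A^+_{k,k+1}$ with $x^p\equiv f\bmod p^{1/2}$. As $f$ is $\Gamma_j$-invariant, we have $v(\gamma x-x)\geq1/(2p)$ for all $\gamma\in\Gamma_j$.

Put $W=w_jw_{j+1}\cdots w_k\in A_{k+r,k+1}$. Then $v(W)\geq-1/(4p)$. Applying $\Tr_k,\dots,\Tr_j$ in this order, we see that $\sum_\gamma\gamma W=1$, where $\gamma$ runs through $\Gamma_j/\Gamma_{k+1}$. The element $x'=\sum_\gamma\gamma(Wx)$ lies in $A_{k+r,j}$, and
\[
x'-x=\sum_\gamma(\gamma W)(\gamma x-x)\equiv0\bmod p^{1/(4p)}.
\]
Hence $x'$ is integral and $x'^p\equiv f\bmod p^{1/4}$.
\end{proof}

We claim that $P(r,\delta)$ implies $P(2r,\delta/p)$ whenever $r\delta\leq1/(4p)$. We apply \ref{lem:root} to $p^\delta w_j\in A^+_{j+r,j+1}$, with the pair $(j+r,j+1)$ in place of $(k,j)$. We obtain $x\in A^+_{j+2r,j+1}$ with $x^p\equiv p^\delta w_j\bmod p^{1/4}$. Then
\[
\Tr_j(x)^p\equiv\Tr_j(x^p)\equiv p^\delta\bmod p^{1/4}.
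\]
Since $\delta<1/4$, the function $\Tr_j(x)$ has valuation $\delta/p$ at every point. It is therefore a unit of $A_{j+2r,j}$. The element $x/\Tr_j(x)$ has trace $1$ and valuation at least $-\delta/p$, which proves the claim.

Now $P(1,2\eta)$ holds by \ref{lem:uniform}(2), and $2\eta\leq1/(4p)$. The product $r\delta$ does not increase when $(r,\delta)$ is replaced by $(2r,\delta/p)$. So $P(2^n,2\eta/p^n)$ holds for all $n$. Consequently \ref{lem:root} applies with $j=j_0$ to every $k\geq j_0$. By \ref{para:facts}(3), the completion of $\colim_kA_{k,j_0}$ is perfectoid. We conclude by applying \ref{lem:finite} to the cover $\Spa(A_{j_0})\to X$.
\end{proof}

\begin{cor}\label{cor:smooth}
A non-degenerate torsor over a smooth affinoid is affinoid perfectoid.
\end{cor}
\begin{proof}
We may assume that $X$ has pure dimension $d$. Let $\ell$ run through the coordinate projections $\g\to\Q_p^d$ for a basis of $\g$. Let $\tau$ run through a finite set of generators of $\bigwedge^dT_X$. The functions $J=\det(\ell\circ\theta)(\tau)\in\OO(\wt X)$ have no common zero.

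By \ref{cor:laurent}, each subset $\{|J|\geq|p^r|\}$ is the inverse image of an affinoid open subset of some $X_n$. Over this affinoid, $\ell\circ\theta$ is an isomorphism. So the subset is affinoid perfectoid by \ref{prop:key}. Hence $\wt X$ is acyclic by \ref{prop:glue}, and it is affinoid perfectoid by \ref{lem:criterion}.
\end{proof}

\begin{thm}\label{thm:strata}
Let $\wt V$ be a tower of affinoids. Assume that $V_0$ is a finite disjoint union of smooth Zariski locally closed subspaces $S$, each of which has the following property. There are a profinite set $\Sigma$, a non-degenerate torsor $\wt S\to S$ under a compact $p$-adic Lie group, and an isomorphism of diamonds over $S$,
\[
\wt V\times_{V_0}S\cong\underline\Sigma\times\wt S.
\]
Then $\wt V$ is affinoid perfectoid.
\end{thm}
\begin{proof}
By \ref{lem:criterion}, it suffices to show that the inverse image $\wt Y\subseteq\wt V$ of every reduced Zariski closed subspace $Y\subseteq V_0$ is acyclic. We argue by Noetherian induction on $Y$, the empty case being trivial. By generic smoothness, there is $J\in\OO(V_0)$ such that $Y\setminus\{J=0\}$ is non-empty, smooth, and contained in one stratum $S$. The zero locus of $J$ in $\wt Y$ is acyclic by induction.

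For $r\in\Z$, the space $W=Y\cap\{|J|\geq|p^r|\}$ is a smooth affinoid, and $W\to S$ is an immersion. By functoriality of the Sen map, $\wt S\times_SW$ is a non-degenerate torsor over $W$. It is affinoid perfectoid by \ref{cor:smooth}, and so is its product with $\underline\Sigma$. Thus $\wt Y$ is acyclic by \ref{prop:glue}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\begin{para}
We return to the notation of \ref{para:intro}. The transition maps between minimal compactifications are finite, so we may shrink $K_p$ and assume that $K=K^pK_p$ is neat. Let $(K_{p,n})_{n\geq0}$ be a decreasing cofinal sequence of open normal subgroups of $K_p$, with $K_{p,0}=K_p$. Put $X_n^*=\Sh^*_{K^pK_{p,n}}$, so that $\wt X^*=\Sh^*_{K^p}$.
\end{para}

\begin{para}\label{para:rc}
We recall the input from $p$-adic Hodge theory. Suppose that $\G$ is adjoint, and let $d$ be the dimension of the Shimura variety. Choose a smooth projective toroidal compactification $X_0^{\tor}$ of level $K$. Let $X_n^{\tor}$ be its normalization in the Shimura variety of level $K^pK_{p,n}$. The period map extends to a morphism
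\[
\pi^{\tor}_{\HT}:\wt X^{\tor}\longrightarrow\Fl,
\]
see \cite[\S4]{RC22} and \cite[4.4]{BP21}. Let $\mathfrak n\subseteq\operatorname{Lie}(\G)\otimes\OO_{\Fl}$ be the bundle of nilradicals of the parabolic subalgebras, so that $\det\mathfrak n^\vee=\mathcal L$. By \cite[1.1.4]{RC22}, the logarithmic Sen map of the tower identifies the logarithmic tangent bundle with $\pi_{\HT}^{\tor*}\mathfrak n$. This has two consequences.
\begin{enumerate}
\item The $K_p$-torsor over the open Shimura variety is non-degenerate.
\item On $\wt X^{\tor}$, the bundle $\pi_{\HT}^{\tor*}\mathcal L$ is isomorphic to the pullback of $\Omega^d_{X_0^{\tor}}(\log)$.
\end{enumerate}
In \cite{RC22} these objects live on the pro-Kummer-\'etale site. Their sections define sections on the diamond $\wt X^{\tor}$ by \ref{para:facts}(4), applied to a log affinoid perfectoid covering. Finally, $\Omega^d_{X_0^{\tor}}(\log)$ is the pullback of an ample line bundle $\omega$ on $X_0^*$ \cite[3.4]{Mum77}.
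\end{para}

\begin{lem}\label{lem:strata}
For any $(\G,\mathbf X)$ and any Baily--Borel stratum $S\subseteq X_0^*$, there are a profinite set $\Sigma$ and a non-degenerate torsor $\wt S\to S$ such that $\wt X^*\times_{X_0^*}S\cong\underline\Sigma\times\wt S$.
\end{lem}
\begin{proof}
We use the complex uniformization (\cite{BB66}, \cite[Chapter III]{AMRT10}, \cite[\S6]{Pin90}). Let $\mathbf X^+$ be a connected component of $\mathbf X$. Let $\mathbf X^{+*}$ be the union of its rational boundary components, including $\mathbf X^+$ itself. The connected component of $X_0^*(\mathbb C)$ containing $S$ has the form $\Delta\backslash\mathbf X^{+*}$, where $\Delta=\G(\Q)_+\cap gKg^{-1}$ for some $g\in \G(\mathbb A_f)$. We map $\Delta$ to $K_p$ by $\delta\mapsto(g^{-1}\delta g)_p$. The inverse image of this component in $X_n^*(\mathbb C)$ is
\begin{equation}\label{eq:unif}
\Delta\backslash(\mathbf X^{+*}\times K_p/K_{p,n}).
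\end{equation}

The stratum $S$ is the image of a rational boundary component $F$. The stabilizer of $F$ in $\Delta$ is $\Delta_Q=\Delta\cap\mathbf Q(\Q)$, for a rational parabolic subgroup $\mathbf Q\subseteq\G$. It acts on $F$ through an adjoint quotient $\G_F$ of $\mathbf Q$, and $F$ is a connected component of a Shimura datum for $\G_F$. The image $\Delta_F$ of $\Delta_Q$ in $\G_F(\Q)$ is a neat arithmetic subgroup. It acts freely on $F$, and $S(\mathbb C)=\Delta_F\backslash F$. In particular, $S$ is smooth.

Let $H\supseteq H_0$ be the closures in $K_p$ of the images of $\Delta_Q$ and of $\operatorname{Ker}(\Delta_Q\to\Delta_F)$. Then $H/H_0$ is a compact $p$-adic Lie group. By \eqref{eq:unif}, the reduced inverse image of $S$ in $X^*_n$ is the finite \'etale covering attached to the $\Delta_F$-set $H_0\backslash K_p/K_{p,n}$. The limit of these sets is $H_0\backslash K_p$. A continuous section of $K_p\to H\backslash K_p$ identifies it equivariantly with $(H/H_0)\times(H\backslash K_p)$. We therefore take $\Sigma=H\backslash K_p$, and we let $\wt S$ be the $H/H_0$-torsor defined by $\Delta_F\to H/H_0$.

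It remains to see that $\wt S$ is non-degenerate. By continuity, $\mathbf Q\to\G_F$ induces a homomorphism $H/H_0\to\G_F(\Q_p)$. It suffices to treat the push-out of $\wt S$, which is the torsor defined by the inclusion $\Delta_F\subseteq\G_F(\Q_p)$. A subgroup of finite index of $\Delta_F$ is contained in a neat congruence subgroup of $\G_F(\Q)$. So, on a finite \'etale covering of $S$, this torsor is the pullback of the standard torsor on a Shimura variety for $\G_F$ along a finite \'etale map, up to extension of the structure group. We conclude by \ref{para:rc}(1).
\end{proof}

\begin{proof}[Proof of \ref{thm:main}(1)]
Let $V\subseteq X_0^*$ be an affinoid open subset. Its inverse images in the $X_n^*$ form a tower of affinoids. By \ref{lem:strata}, the finitely many Baily--Borel strata induce a stratification of $V$ satisfying the assumptions of \ref{thm:strata}. Hence the inverse image of $V$ in $\Sh^*_{K^p}$ is affinoid perfectoid. In it, the boundary is the zero locus of the ideal of the boundary of $V$.
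\end{proof}

\begin{proof}[Proof of \ref{thm:main}(2)]
The open Shimura variety is dense in $|\Sh^*_{K^p}|$, and $\Fl$ is separated. So an extension of the period map is unique, and it inherits the $\G(\Q_p)$-equivariance. The period map factors through the tower of the adjoint datum, and the maps to the minimal compactifications for the adjoint datum are finite. In view of (1), we may thus assume that $\G$ is adjoint.

The maps $X_n^{\tor}\to X_n^*$ are proper and birational with normal target. So they are surjective with geometrically connected fibres. Their limit $q:\wt X^{\tor}\to\wt X^*$ is quasi-compact and surjective. Its fibre over a geometric point $\Spa(C',\OO_{C'})$ is a limit $\wt Y$ of connected proper rigid spaces $Y_n$ over $C'$.

We claim that $\OO(\wt Y)=C'$. By the primitive comparison theorem in degree $0$ \cite[3.17]{Sch13b} and \ref{para:facts}(2), the module $H^0(\wt Y,\OO^+/p)$ is almost isomorphic to $\OO_{C'}/p$. So any integral function on $\wt Y$ is congruent to a constant modulo $p^{1/2}$. Subtracting this constant, rescaling and repeating, we obtain the claim.

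By \ref{para:rc}(2), a section of $\mathcal L$ pulls back to a section of $q^*\omega$. By the claim and \ref{para:facts}(4), it descends to a section of $\omega$ on $\wt X^*$. The descended sections have no common zero, so they define a morphism from $\wt X^*$ to the projective space in which $\mathcal L$ embeds $\Fl$. As $q$ is surjective, this morphism factors through $\Fl$. We obtain the required extension $\pi_{\HT}$, together with an isomorphism $\pi_{\HT}^*\mathcal L\cong\omega$ on $\wt X^*$.

Finally, let $U\subseteq\Fl$ be a rational open subset defined by sections of $\mathcal L^a$. We apply \ref{prop:hasse} to their pullbacks and to the ample bundle $\omega^a$. It shows that $\pi_{\HT}^{-1}(U)$ is the inverse image of an affinoid open subset of some $X_n^*$, and hence of one at every smaller level. It is affinoid perfectoid by (1).
\end{proof}

\section{Remark on Functions of Finite Level}

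\begin{para}
As in \ref{thm:known}, the limit in \ref{thm:main} is taken in diamonds. The glueing argument \ref{prop:glue} does not show that functions of finite level are dense in the ring of functions on the inverse image of an affinoid. We make no such claim near the boundary.

Over a smooth base, density does hold locally. Indeed, the proof of \ref{cor:smooth} shows that a non-degenerate torsor over a smooth rigid space is covered by strongly perfectoid towers of affinoids. It is therefore a perfectoid object of the pro-\'etale site in the sense of \cite[4.3]{Sch13a}, as predicted by the ``if'' part of Rodr\'iguez Camargo's conjecture when the log structure is trivial. This applies to the interior of $\Sh^*_{K^p}$, and to each torsor $\wt S$ of \ref{lem:strata}.
\end{para}

\end{document}
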